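# Seese's Conjecture and the MSO Transduction Hierarchy in Every Arity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every class of finite structures in a finite relational language either MSO-transduces all grids, or is equivalent under MSO transductions to a class of coloured trees. The arity is arbitrary, and no counting quantifiers are used. This gives Seese's conjecture for finite relational structures: a class with a decidable MSO theory is a transduction of trees. It also determines the whole MSO transduction hierarchy, answering a question of Blumensath and Courcelle. The proof uses the fact that, in monadically dependent structures, dependence between indiscernible sequences is witnessed by single elements. We capture this dependence by a definable sparse graph.

## 1 Introduction

The following question goes back to Seese [20]:

> *On which classes of finite structures is monadic second-order logic (MSO) decidable?*

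MSO is decidable on finite trees and undecidable on finite grids. Seese conjectured that decidability always comes from trees.

**Conjecture 1.1.** If a class of finite relational structures has a decidable MSO theory, then it is an MSO transduction of a class of trees.

For graphs, the conclusion means bounded clique-width [12]. The conjecture also has a structural form. Call a class *MSO-dependent* if it does not transduce all finite graphs, or equivalently all grids. This is the MSO counterpart of monadic dependence [1], which governs first-order model checking on hereditary graph classes [15]. One expects every MSO-dependent class to be a transduction of trees.

The classical results in this direction strengthen the logic. The first adds a parity predicate.

**Theorem 1.2** (Courcelle and Oum [13]). Every graph class of unbounded clique-width transduces all grids in MSO with parity.

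The second allows quantification over sets of tuples of the relations. This amounts to passing to incidence structures.

**Theorem 1.3** (Blumensath and Courcelle [2]). Under MSO transductions of incidence structures, every infinite class of finite structures is equivalent to one of the following: the trees of height at most $n$, for some $n$; the paths; the trees; the grids.

Blumensath and Courcelle asked whether the same list holds for plain MSO. There, Conjecture 1.1 has been verified for many special graph classes [11, 14].

Higher arities bring a further difficulty. Tuples cannot be coloured, and the Gaifman graph may carry no information. Przybyszewski and Toruńczyk [18] dealt with this for monadically stable classes in first-order logic. They introduced flips of relational structures and showed that flips describe forking. We need a similar description that assumes no stability, works at unbounded distance, and is definable throughout a finite structure at once.

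## 2 Contribution

**Theorem 2.1.** The following conditions are equivalent for a class $\mathcal C$ of finite structures in a finite relational language:

1. $\mathcal C$ is MSO-dependent;
2. there are MSO transductions $\tau,\sigma$ such that, for each $\mathbf A\in\mathcal C$, some output of $\tau$ on $\mathbf A$ is a coloured tree from which $\sigma$ recovers $\mathbf A$;
3. $\mathcal C$ is an MSO transduction of a class of trees.

**Corollary 2.2.** Conjecture 1.1 holds in every finite relational language.

**Corollary 2.3.** The classification of Theorem 1.3 holds for plain MSO transductions.

We treat finite structures only. The proof uses compactness and gives no explicit bounds.

### 2.1 Overview of the proof

A *skeleton* is a definable structure made of unary functions. In an MSO-dependent class, skeletons have bounded treewidth. We build a skeleton in which any two dependent indiscernible sequences are joined by many paths. Its tree decomposition then decomposes the original structure.

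The main step is to *flatten* a relation (Theorem 6.1). We find a definable tree at whose nodes of large degree the relation is constant, up to a finite colouring. A decomposition into approximate modules isolates parameters, and fixing them lowers the arity. Each unsuccessful round leaves a new obstruction attached to one indiscernible sequence. Monadic dependence bounds the number of obstructions.

### 2.2 Relationship to other work

Lowering the arity by fixing parameters follows the flips of [18]. The model-theoretic input is due to Braunfeld and Laskowski [5, 6]. We rely on the definability of tree decompositions, by Bojańczyk and Pilipczuk [3], and of laminar trees, by Campbell and Köhler [8]. Siebertz [21] recently obtained definable decompositions for graphs of bounded clique-width and discusses Conjecture 1.1 in that setting. We do not use his result.

Our modules are a variant of Fraïssé's intervals; compare [7]. The one-level delay in Section 5 is inspired by the delayed decompositions of Bourneuf and Thomassé [4]. Iterated deletion of layers goes back to Klein, Plotkin and Rao [16]. Lemma 4.1 adapts Courcelle's use of depth-first search to define orientations.

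**Paper outline.** Section 3 sets up the tools, and Section 4 proves three choice principles. Section 5 develops the decomposition, which Section 6 uses to flatten relations. Section 7 builds the final skeleton. Section 8 proves Theorem 2.1 and its corollaries.

## 3 Preliminaries

### 3.1 Transductions and skeletons

A *transduction* takes a fixed number of copies of a structure, chooses finitely many subsets as *parameters*, and defines its output by MSO formulas [12]. Until Section 8, all classes are MSO-dependent.

An object attached to each structure of a class is *definable* if fixed formulas define it in this way, for suitable parameters. Adding definable objects preserves MSO-dependence. Elements of the copies are *nodes*. A family is *indexed* if it is in definable bijection with a set of nodes.

An *array of order $n$* is a set of $n^2$ elements with two equivalence relations, rows and columns, such that each row meets each column once. Marking elements of an array encodes bipartite graphs. Hence fixed formulas define only arrays of bounded order.

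A *skeleton* is a definable structure on nodes, including the original elements, with only unary functions and unary predicates.

A set family is *weakly partitive* if it contains the universe and the singletons, and is closed under union, intersection and difference of overlapping members. Its *strong* members, those that overlap no other, form a tree. A strong member with at least three children is *prime*, *complete* or *linear* [9]. This means, respectively, that the unions of children in the family are the trivial ones, all of them, or the intervals of an order.

**Fact 3.1.**

(a) The tree of a definable laminar family is a skeleton. So is the tree of a definable weakly partitive family, with its node types and orders [8].

(b) A definable graph that excludes a fixed biclique has bounded degeneracy [17]. It is therefore contained in the Gaifman graph of a skeleton [10], and its edges are indexed.

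(c) Skeletons have bounded treewidth, by the grid theorem [19, 12]. They have tree decompositions of bounded width that are again skeletons [3].

### 3.2 Positions and links

We phrase Ramsey arguments in a limit of the class. Equip each structure with all finite objects built over it, including the chosen parameters. Pass to a highly saturated extension of an ultraproduct. Words such as "set" and "node" refer to objects of this limit.

A *position* is a sequence $x=(x_i)_{i\in\mathbb Q}$ of nodes. Positions considered together are jointly indiscernible in this rich language, over the parameters. A position is either *constant* or *moving*, which means that its terms are distinct. If each index has a tuple with some property, Ramsey's theorem lets us choose these tuples to form further positions. To *freeze* a position, extend the index order at one end and replace the position by its term at a new index.

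The reduct of the limit to finitely many definable relations is monadically dependent [6]. An element *cuts* a sequence if the sequence is not indiscernible over it in this reduct.

**Fact 3.2** ([5]). In a monadically dependent structure, the following hold for indiscernible sequences without endpoints.

(a) If no element of a set cuts a sequence, then the sequence is indiscernible over that set.

(b) No element cuts both of two mutually indiscernible sequences.

Positions $x,y$ are *linked* if $y_0$ cuts $x$. They are *$\Psi$-linked* if each cuts the other by a formula from $\Psi$.

**Lemma 3.3.** Being linked is an equivalence relation on moving positions. Two tuples of positions with no link between them are mutually indiscernible.

*Proof.* Suppose that $\bar q$ is not indiscernible over the terms of $\bar p$. By Fact 3.2(a), one term of one position $p$ cuts it. By joint indiscernibility, $p$ is then not indiscernible over the terms of $\bar q$, so one of those terms cuts $p$. This gives symmetry and the second claim. Transitivity follows from Fact 3.2(b). ∎

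Compactness makes this uniform. For each $\varphi$ there is a finite $\Psi$ such that, whenever $\varphi(\bar p_i,\bar q_l)$ depends on $(i,l)$, some coordinate of $\bar p$ is $\Psi$-linked to one of $\bar q$. Likewise, a bounded chain of $\Psi$-links gives a $\Psi'$-link for some finite $\Psi'$. These formulas are first-order in the relations involved.

**Lemma 3.4.** Fix $\varphi$ and a finite $\Psi$. Let $x$ be a position and $\bar c_1,\dots,\bar c_t$ tuples of constants. Let $\bar u_1,\dots,\bar u_t$ consist of terms, with indices in $\{-1,0,1\}$, of positions $\Psi$-linked to $x$. Suppose that $\varphi(\bar c_s,\bar u_s)$ holds for all $s$, and $\varphi(\bar c_s,\bar u_{s'})$ fails for $s<s'$. Then $t$ is bounded.

*Proof.* Otherwise there is such a family indexed by $s\in\mathbb Q$ and indiscernible over $x$. By Fact 3.2(a), the sequences $x$ and $(\bar c_s)$ are mutually indiscernible. Some entry of $\bar u_0$ cuts $(\bar c_s)$. It also cuts $x$, contradicting Fact 3.2(b). ∎

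### 3.3 Stars

A moving position $x$ of leaves of a tree is *spread* at a node if its terms lie below different children of that node. If it is spread at no node, it is *strung*. Then, possibly after reversing the indices, there is an ascending chain of nodes $h_l$ such that $x_i$ is below $h_l$ exactly when $i\le l$.

A *star* is a set $C$ of elements with an equivalence relation $\approx$. A tuple from $C$ is *rainbow* if its entries are pairwise inequivalent. Each skeleton comes with two finite lists.

- The first consists of relations on elements that are MSO-definable in the skeleton alone. Whenever we put an object into a skeleton, we list the relations that our argument mentions.
- The second consists of definable families of stars. Their classes are indexed, and each class node points to a node for its star.

A listed star *catches* $x$ if the terms of $x$ lie in different classes, and the position of their class nodes is linked to $x$ in the skeleton. A star $C$ is *around* $x$ if:

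- the terms of $x$ lie in different classes of $C$;
- each listed relation is constant on the rainbow tuples of $C$;
- these tuples are also rainbow in every listed star that catches $x$.

In that case $x$ is spread in each tree of the skeleton, and all rainbow pairs of $C$ have the same least common ancestor there.

**Lemma 3.5.** For every skeleton $H$ there is a definable tree $T$ whose leaves are the nodes of $H$. There is also a definable finite colouring of the pairs $(t,v)$ with $v$ below $t$, such that the following hold.

(a) If $x$ is spread at $t$, then the elements of its colour, grouped by the children of $t$, form a star around $x$.

(b) A position spread at $t$ is symmetric for all relations definable in $H$. Any position linked to it in $H$ lies termwise below the same children.

(c) For every set of children of a node, boundedly many nodes of $H$ separate the leaves below them from all other leaves.

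*Proof.* Take the decomposition from Fact 3.1(c), and attach each node of $H$ to its highest bag. This gives (c).

Colour $(t,v)$ by the MSO type, of sufficient rank, of the part of $H$ at the child containing $v$, with $v$ and the bag of $t$ marked. By the Feferman–Vaught theorem, listed relations are constant on rainbow tuples of one colour. The same theorem gives (b).

If a star catches $x$, then by (b) its node lies in the bag of $t$. For each star node in this bag, record in the colour whether $v$ belongs to that star with its class node below the same child. This gives (a). ∎

## 4 Choosing representatives

We will process many nested substructures at once. Each needs its own parameters, so its elements must be indexed. This section provides the indexing.

**Lemma 4.1.** Let $N(a)$ be definable nonempty sets, one for each node $a$ in some set. There is a definable function $f$ with $f(a)\in N(a)$.

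*Proof.* View the sets as hyperedges. In each connected component, choose a vertex, assign it to all hyperedges containing it, and delete them. Recurse on the new components. In each, choose a vertex that lies in a hyperedge just deleted, its *linking* hyperedge. Colour each chosen vertex, and the hyperedges assigned to it, by the parity of the recursion depth.

Consider a component that arises in the recursion. Its first vertex is its only chosen vertex whose hyperedges in the component all have the colour of that vertex. So each step is definable from the component.

It remains to guess and verify a branch $v_1,\dots,v_k$. Guess its vertices and its linking hyperedges $a_1,\dots,a_{k-1}$ as two sets. Here $a_i$ contains $v_i$ and $v_{i+1}$, but no earlier vertex of the branch. Start from $v_k$, and add a guessed vertex whenever it is the only missing guessed vertex of a guessed hyperedge. The vertices can be added only in reverse order. Hence their order is MSO-definable. ∎

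**Lemma 4.2.** Consider a definable family of sets, each partitioned into indexed *parts*. Suppose each set also has a definable family of disjoint subsets, its *classes*. There is an $n$ such that the classes meeting at least $n$ parts are indexed, and so are their nonempty intersections with parts.

*Proof.* In a single set, the incidence graph of classes and parts is definable. A large biclique in it would give a large array. So it has an orientation of bounded outdegree $d$.

Colour the classes with boundedly many colours so that the ends of each directed path of length two differ. Each part stores the colours of its out-neighbours. A colour is *frequent* for a class if all but $d$ of the parts meeting the class store it. A part *owns* a class that it meets if it stores all frequent colours of that class. This notion uses parameters only on parts.

The colour of a class is frequent for it, so a part owns only its out-neighbours. Each class is owned by all but boundedly many of the parts it meets.

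By $d$ applications of Lemma 4.1, each part picks an element of each class it owns. This indexes the owned intersections, and marking one per class indexes the classes. The remaining intersections are indexed from the class nodes, again by Lemma 4.1. ∎

**Lemma 4.3.** Let $T$ be a definable tree, with a definable equivalence $\equiv_X$ on the leaves below each node $X$. Suppose that, for some $K$, no $K$ leaves are pairwise inequivalent for $K$ different nodes $X$. Then one can definably choose a representative of every class of every $\equiv_X$, and the pairs (node, class) are indexed.

*Proof.* The graph joining $X$ to its representatives excludes a biclique. So the last claim follows from the first, by Fact 3.1(b).

Let $\kappa$ be a class of $\equiv_X$. We descend from $X$, so it suffices to choose, at each node $p$, a child that meets $\kappa$.

A *frame* consists of a set $S$ of leaves, a top-down list of ancestors of $p$, and a stack of partitions of $S$. The parts of the last partition are indexed. The initial frame has the leaves below $p$, all ancestors of $p$ including $p$, and the partition into children. Given a frame that meets $\kappa$ and lists $X$, we will output a nonempty bounded family of parts of one partition, all meeting $\kappa$.

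If the output consists of indexed parts, we can then *select* one of them. Join two parts of a frame if they occur together in some output. Suppose this graph has an infinite biclique, with mutually indiscernible sides $(P_a)$ and $(P'_b)$. Take a node $X$ and equivalent leaves $y\in P_0$, $y'\in P'_0$ that witness an edge. The pair $(X,y)$ determines $P'_0$ up to finitely many choices, and $y$ cuts $(P_a)$. By Fact 3.2, $X$ cuts $(P'_b)$. Symmetrically it cuts $(P_a)$, a contradiction. So the graph has a bounded colouring, and we select the part of least colour.

At recursion depth $d$, call a subset of $S$ *broad* if it has $n_d$ leaves that are pairwise separated by all the partitions. A set that is not broad has a cover by boundedly many parts. The parts occurring in inclusion-minimal covers of that size form a bounded family. Its members from the first possible partition are the *default output* of the set.

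If $\kappa\cap S$ is not broad, return its default output. Otherwise, refine $S$ successively by the listed equivalences, obtaining a tree of subsets. The *residue* of a broad node consists of its leaves that lie in no broad child.

Lemma 4.2 indexes the broad residues and their intersections with the last partition. Its constant is independent of $n_d$, because in a single frame we may mark the broad nodes by a parameter. Fact 3.1(a), applied to sets of broad residues, then indexes the nodes with at least two broad children, and those children.

Descend from $S$. At a broad node $Q$ meeting $\kappa$, apply the first rule that fits. In rules 2 and 4, let $X'$ be the listed node that splits $Q$.

1. If $Q\subseteq\kappa$, go down to the first node with a broad residue or two broad children. Choose a leaf in it by Lemma 4.1, and return its part.
2. If $\kappa$ meets the residue, and the intersection is not broad, return its default output. If it is broad, recurse on the residue with the list following $X'$.
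3. If $\kappa$ meets only one child, go to that child.
4. Recurse on the union of the broad children, with the list following $X'$ and with these children as a new partition. If the answer consists of children, select one and continue. Otherwise return the answer.

In both recursive calls $\kappa$ meets two children, so $X'$ strictly precedes $X$.

A broad set at depth $K$ would contain $K$ leaves that are pairwise inequivalent for all $K$ nodes $X'$, provided $n_K$ is large. Indeed, its $n_K$ witnesses lie in different children at a call of type 4. At a call of type 2, each child contains fewer than $n_d$ of them. So the recursion stops at depth $K$. Each descent is deterministic, and can be guessed and verified in MSO. ∎

## 5 Modules, guards and windows

### 5.1 Instances and tests

Fix an $m$-ary relation $R$. An *instance of arity $j$* consists of:

- a structure with the relation $R$, and a subset $W$;
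- a choice of $j$ *inner* coordinates of $R$;
- for each remaining *outer* coordinate $q$, a set $O_q$ disjoint from $W$;
- an equivalence $\sim$ that relates no element of $W$ to an element of $O=\bigcup O_q$.

The $\sim$-classes in $W$ are *units*. A tuple is *admissible* if its entries are pairwise inequivalent, its inner entries lie in $W$, and its outer entries lie in the respective $O_q$. Its *value* is the truth value of $R$. A *sub-instance* is obtained by shrinking $W$, and classes of instances are closed under this operation.

The skeletons that we build for an instance, and their parameters, live on copies of $W$. So they can be built simultaneously for a definable family of instances whose elements are indexed.

Let $x$ be a position in $W$ with terms in different units. Let $p$ be a position in $W$ linked to $x$, possibly $x$ itself. A *test* for $p$ consists of an inner coordinate and positions $\bar u$ for the other coordinates, such that $(p_0,\bar u_0)$ and $(x_l,\bar u_0)$ are admissible and have different values, for $l=1$ or $l=-1$. By Ramsey's theorem, tuples that distinguish two terms of $x$ yield a test for $x$ made of such tuples. We call $x$ *anchored* if it has a test with a constant inner coordinate.

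A test is *tight* if no nonempty set of its moving coordinates can be frozen so as to leave a test. Coordinates linked to neither $p$ nor $x$ can be frozen together, by Lemma 3.3. So there is a finite set $\Psi_0$ of first-order formulas in $R$ such that every moving coordinate of a tight test is $\Psi_0$-linked to $p$ or $x$. We also include in $\Psi_0$ the formulas that Section 3.2 provides for $R$.

*Closely linked* will mean $\Psi$-linked for a fixed finite set $\Psi$ of first-order formulas in $R$ and $\sim$. These formulas are evaluated in the ambient structure and do not mention $W$.

### 5.2 Modules

For the rest of this section, let $j\ge2$. Sets are sets of units.

A unit $v\notin Y$ is *pure* on $Y$ if any two admissible tuples that contain an element of $v$, and differ only in entries from $Y$, have the same value. Otherwise $v$ is *mixed* on $Y$. Let $Y^+$ be $Y$ together with its mixed units, and let $Y^{+k}$ be the $k$-th iterate. A *module* is a nonempty set with $Y^+=Y$.

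**Lemma 5.1.**

(a) If $Y\cap Y'\ne\emptyset$, then $(Y\cup Y')^+=Y^+\cup Y'^+$.

(b) The modules and the single units form a weakly partitive family.

(c) If $a,b$ are pure on $Y$ and one unit of $Y$ is mixed on $\{a,b\}$, then all units of $Y$ are.

*Proof.* Purity says that values are preserved by permuting the units of $Y$, with any choice of elements in them. The permutations of $Y$ and $Y'$ generate those of $Y\cup Y'$, which gives (a). For (c), transpose two units of $Y$ in the witnessing tuples.

For (b), only differences need an argument. Let modules $Y,Y'$ overlap, and let $v\in Y\cap Y'$. Consider tuples that contain $v$ and differ only in entries from $Y\setminus Y'$. They have an entry outside $Y'$, so we may exchange $v$ with a unit of $Y'\setminus Y$. That unit is pure on $Y$. ∎

### 5.3 Guards

The *blocks* of a set $X$ are the maximal nonempty sets $Y$ with $Y^+\subseteq X$. They are disjoint by Lemma 5.1(a). Iterating gives the *refinement tree* of $X$. A nonempty set $Y$ lies in a block of depth $d$ exactly when $Y^{+d}\subseteq X$.

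Fix a prime strong module $N$, and call its children *atoms*. Choose a *root atom*, and let $X_0$ be its complement in $N$. Unless stated otherwise, blocks belong to the refinement tree of $X_0$. They are unions of atoms. Write $Z^{\uparrow k}$ for the $k$-th ancestor of a block, with $X_0^{\uparrow1}=N$.

A subset of $X_0$ is *large* if it meets two atoms. A large set $Y$ generates the module $N$, so it lies in a deepest block $Z(Y)$.

Let $Z\neq X_0$ be a block and let $a\in Z^{\uparrow1}\setminus Z$. By maximality of $Z$, some unit of $Z^{\uparrow2}\setminus Z^{\uparrow1}$ is mixed on $Z+a$. Call it a *successor* of $a$.

Let $a,b$ be pure on a nonempty set $Y$. Write $a\to b$ if $b$ is mixed on $Y+a$. This arc is *covering* if the units of $Y$ are mixed on $\{a,b\}$. By Lemma 5.1, both notions are unchanged if $Y$ is enlarged to a set on which $a,b$ remain pure. A *guard* of $Y$ is a nonempty set $g$ of at most four units, pure on $Y$, from each of which a covering arc can be reached inside $g$.

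**Lemma 5.2.** If a block $Z$ has depth at least $4$, then all but at most one of its children have a guard in $Z^{\uparrow4}\setminus Z$.

*Proof.* Take two children, and units $y',y''$ in them. Some $a\notin Z$ is mixed on $\{y',y''\}$. Let $b,b_2,b_3$ be its consecutive successors.

Replace $a$ by $b$ in the two witnessing tuples. Their values become equal, since $b$ is pure on $Z$. So one value changes. Hence $a\to b$ is covering for one of the two children, say $Y$.

We show that $\{a,b,b_2,b_3\}$ is a guard of $Y$. If $a$ and $b$ were both pure on $Y+b_3$, then $b_3$ would be mixed on $\{a,b\}$, which is false. So $b_3\to a$ or $b_3\to b$.

It remains to consider $b$. We are done if $b\to a$ or $b_2\to a$. Otherwise $a$ is pure on $\{b,b_2\}$. Take two tuples showing that $b$ is mixed on $\{y,a\}$ for some $y\in Y$, and replace $b$ by $b_2$. Again one value changes. That tuple cannot contain $a$, so it contains $y$. Thus $b\to b_2$ is covering. ∎

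A child with no such guard is *heavy*.

For $X\subseteq X_0$, a large union of atoms $Y$ is *guarded in $X$* if it has a guard $g$ with
$$g\cap Y^{+10}=\emptyset\qquad\text{and}\qquad (Y\cup g)^{+2}\subseteq X .$$
The *children* of $X$ are the unions of the intersection components of its guarded sets, together with the remaining atoms. Starting from $X_0$, iterate this construction down to the atoms. Do so in every prime strong module. Together with the strong modules and the single units, this gives a laminar family $\mathcal F$.

**Lemma 5.3.** The family $\mathcal F$ is definable and has the following properties.

(a) If a member $P$ has at least two units, then $P^+$ is contained in the parent of $P$.

(b) Let $P\subseteq X_0$ be a large member. Every large block at least $7$ levels below $Z(P)$ is contained in $P$ or disjoint from it.

(c) Let a large block $Z$ lie in a member $X\subseteq X_0$ but in no child of $X$. All steps from $Z(X)$ down to $Z$ are heavy, except possibly the first $15$ and the last $10$.

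*Proof.* Let $P$ be a large child of $X$. Among its guarded sets, choose $Y$ such that $Z=Z(Y)$ has least depth $d$, and let $g$ be its guard. Blocks of equal depth are disjoint, so $P\subseteq Z$ and $Z=Z(P)$.

Suppose that $Z^{+k}$ meets $g$. Then $Z^{+(k+4)}$ contains a covering arc, so $Z^{+(k+5)}\supseteq Y^{+9}$. Since $Y^{+(d+1)}\not\subseteq X_0$ and $Z^{+d}\subseteq X_0$, we get $k\ge4$. Thus $g$ misses $Z^{+3}$, and
$$Z^{+2}\subseteq g^+\subseteq X,\qquad (Z\cup g)^{+2}\subseteq X.$$
This gives (a), which is trivial for the other members. It also shows that large blocks at least $7$ levels below $Z$ are guarded in $X$, which gives (b).

For (c), any other non-heavy step supplies a guard by Lemma 5.2. By (b), this guard makes $Z$ guarded in $X$, a contradiction.

The child relation is definable. So it suffices to encode each branch $X_0\supset\dots\supset X_k$ by boundedly many sets. Let $a_i$ be the tail of a covering arc in the guard chosen for $X_i$, and put $S_i=(X_k+a_i)^{+2}$. Then $X_i\subsetneq S_i\subseteq X_{i-1}$. The chain $(S_i)$ is definable from $X_k$ and $\{a_1,\dots,a_k\}$. With $D=\bigcup_i(S_i\setminus X_i)$ and $S_{k+1}=\emptyset$, we have $X_i=S_i\setminus(D\setminus S_{i+1})$. ∎

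### 5.4 Samples and windows

Fix constants $L$ and then $k$, both large in terms of $m$.

The *sample* of $X\in\mathcal F$ is the following sub-instance. For each descendant $Q$ at depth $50$ that has a child with more than $k$ units, keep $k$ units of one such child, with one element of each. Discard the rest of $Q$. Keep everything else in $X$. By Lemma 5.3(a), the $k$ kept units form a module of the sample.

The elements of all samples are indexed. For this, let each node choose its $k$ elements among those chosen by its children. The *copy* of an element is itself if it is kept, and the kept element of its unit if that unit was reduced to one element. Otherwise it is a fixed kept element of $Q$.

The descendants at depth $49$ are *cells*. A tuple is *wide* if its inner entries do not all lie in one cell. By Lemma 5.3(a), moving entries within the sets $Q$ preserves the value of a wide tuple. Similarly, entries can be moved within cells if the tuple does not lie in one descendant of depth $48$.

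Each step down between large members of $\mathcal F$ moves $Z(\cdot)$ at least one level down. Hence Lemma 5.3(b) gives:

(†) Suppose that no grandchild of $X$ contains the large block $Z$. Then no descendant of $X$ at depth $48$ is split by $Z$, by an ancestor of $Z$, or by a block at most $31$ levels below $Z$.

Let $X\subseteq X_0$ be a large member. From each block $15$ levels below $Z(X)$, follow heavy steps while the block is large and lies in $X$ but in no child of $X$. The differences of consecutive blocks on these *heavy paths* are *layers*. Colour each layer by its depth modulo $L$.

Let $U_\gamma$ be the sample of $X$ without the layers of colour $\gamma$. The block just below a removed layer induces a module of $U_\gamma$.

A position is *beyond* a block $Z$ if it lies in $X_0\setminus Z^{\uparrow1}$. Nothing is beyond $N$.

**Lemma 5.4.** There are a constant $c$ and a skeleton with the following property. Let $C$ be a star around $x$. Either

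- all rainbow tuples of $C$ have the same value for each choice of outer entries, and $x$ is not anchored; or
- there are sub-instances $U$ (the *window*) and $B$, obtained by sampling, a set $Y_0\subseteq U$, and a set $Z$ that is a block or $N$, satisfying (W1)–(W3).

(W1) In $U$, the $c$-fold closure of two terms of the copy of $x$ is not contained in $Y_0$.

(W2) $Z$ contains $C$, and it contains the module of $B$ generated by the copy of $x$. If $x$ is anchored, then so is its copy in $B$.

(W3) Every position in $U\setminus Y_0$ lies in a single unit or is closely linked to a position beyond $Z$.

The sets $U$ and $B$ come from families in the skeleton whose elements are indexed. For each $U$, the set $Y_0$ is a part of one of boundedly many definable partitions.

*Proof.* Put into the skeleton $\mathcal F$, the samples, the sets $U_\gamma$, and their trees of strong modules. In each of these trees, $x$ or its copy is spread, and not at a linear node.

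Suppose it is spread at a complete node. Two rainbow tuples can be connected by changing one entry at a time. Each change takes place inside a union of two children that misses another inner entry, so the value is preserved. The position is not anchored there either, since a constant of a test is mixed on any two terms.

Below, we always make a given anchored test survive in the sets we use. So a complete node gives the first alternative, and we may assume that all nodes in question are prime. Let $N$ be the prime node in $W$.

Suppose that $x$ is strung in the refinement tree, and let $X$ be the member of $\mathcal F$ at which it is spread. By Lemma 5.3, the string lies on a heavy path of $X$. Choose $\gamma$ to avoid the colours of $x$ and of the test. Then $U_\gamma$ has a module containing infinitely many terms of the copy, but not all. This is impossible at a prime node.

So $x$ is spread at a block $Y$. Take a unit outside $Y$ that is mixed on two terms, and follow its successors. We define a sample $U^\circ$, a subset $Y^\circ$, and the sets $B,Z$ in three cases.

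1. *$Y$ has depth less than $30$.* Let $U^\circ=B$ be the sample of $N$, let $Y^\circ=X_0\cap U^\circ$, and let $Z=N$.

In the other cases, let $X$ be the smallest member containing $Y^{\uparrow30}$.

2. *$Y^{\uparrow30}$ is at most $30+m$ levels below $Z(X)$.* Let $U^\circ$ be the sample of the parent of $X$, and let $Y^\circ=X\cap U^\circ$. In the refinement tree of $X$, take the block of depth $9$ containing $Y$, and let $B$ be its trace on $U^\circ$. Let $Z\supseteq B$ be the block $9$ levels below $Z(X)$. By Lemma 5.3(b), $Z^{\uparrow1}\subseteq X$.

3. *Otherwise.* By Lemma 5.3(c), the blocks $Y^{\uparrow40},\dots,Y^{\uparrow(42+m)}$ lie on a heavy path of $X$. Choose $Z$ among the first $m+1$ of them so that the colour $\delta$ of $Z^{\uparrow1}\setminus Z$ avoids $x$ and the test. Let $B=U_\delta$.

   Choose a level at least $2$ below $Y$ and at most $L-4$ below $Z$. Require its colour $\gamma$ to avoid $x$, the test, and the tuples witnessing the successors up to $Z^{\uparrow2}$. These involve boundedly many colours, independently of $L$. Let $U^\circ=U_\gamma$, and let $Y^\circ$ consist of its units not coloured $\delta-1$.

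In each case, the successors leave $Y^\circ$ within boundedly many steps. Their witnessing tuples are wide by (†), so they can be copied into $U^\circ$. An anchored test has its inner entries in $Y^{\uparrow1}$, and can be copied into both $U^\circ$ and $B$.

In case 3, $Z\cap B$ is a module of $B$. It contains the prime node at which the copy of $C$ is spread. Together with (†), this gives (W2), which is immediate in the other cases.

Every unit of $U^\circ\setminus Y^\circ$ is beyond $Z$, or lies in one fixed module of $U^\circ$ that contains no term of the copy. This module is the root atom, or in case 3 the part of the heavy path below the chosen level.

Finally, take the prime node of $U^\circ$ at which the copy is spread. Sample once more, by reducing each of its children to at most $k$ units. Call the result $U$; the cells of this last sampling are those children. Let $Y_0$ come from the children contained in $Y^\circ$. Then (W1) holds.

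Consider a position in $U\setminus Y_0$. If it stays in one child, then it lies in one unit. Otherwise it runs through different children, which also contain a position beyond $Z$. If these children are single units, the two positions are linked by $\sim$. If they are modules, primeness gives tuples that distinguish the children and do not depend on the element chosen in a child. So the two positions are closely linked. This proves (W3). ∎

**Lemma 5.5.** Fix a finite $\Psi$. Consider $t$ sub-instances of one instance, with prime modules $N_s$ and blocks $Z_s$ such that $N_{s+1}\subseteq Z_s$. Suppose that $Z_t$ has at least $m$ units. Suppose also that for each $s$ some position $p^s$ beyond $Z_s$ is $\Psi$-linked to the same position $x$. Then $t$ is bounded.

*Proof.* Let $A_s=N_s\setminus Z_s^{\uparrow1}$, and let $r_s$ be a unit of the root atom of $N_s$. Work in the sub-instance on $A_1\cup\dots\cup A_t\cup Z_t$. Let $\varphi(r,v)$ say that $r$ belongs to the module generated by $Z_t+v$. This is one MSO formula with two set parameters.

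The set $A_{s+1}\cup\dots\cup A_t\cup Z_t$ is a module. So $\varphi(r_s,p^{s'}_0)$ fails for $s<s'$.

To see that $\varphi(r_s,p^s_0)$ holds, follow successors from $p^s_0$ to the root atom. Each successor is pure on $Z_s^{\uparrow1}$. In its witnessing tuples, we may therefore move the entries from $Z_s^{\uparrow1}$ into $Z_t$. At the last step, all units of the root atom are mixed. Now apply Lemma 3.4. ∎

## 6 Flattening a relation

A star in an instance is *flat* if, for each choice of outer entries, all its rainbow tuples have the same value.

**Theorem 6.1.** For every class of instances of arity $j$ there is a skeleton such that, for every position $x$ in different units and every star $C$ around $x$, either $C$ is flat or $x$ is $\Psi_j$-linked to a position in $O$. Here $\Psi_j$ is a finite set of first-order formulas in $R$. It depends only on $j$ and on the underlying class of $R$-structures.

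We prove this together with Lemmas 6.2 and 6.3, by induction on $j$ and for all relations $R$ at once. Put $\Theta=\Psi_0\cup\dots\cup\Psi_{j-1}$.

### 6.1 Outcomes

Let $C$ be a star around $x$. We consider four *outcomes*.

- **Leak.** A position in $W$ that is closely linked to $x$ is $\Theta$-linked to a position in $O$.
- **Unit.** A position closely linked to $x$ lies in a single unit disjoint from $C$.
- **Hard.** There is a tight test for $x$ itself whose constants $\bar c$ include all outer coordinates and at least one inner coordinate. These constants lie in units disjoint from $C$, and $R(\bar c,\cdot)$ is constant on the rainbow tuples of $C$.
- **Soft.** There is a tight test for a position closely linked to $x$, whose constants $\bar c$ include all outer coordinates. For some set $S\supseteq C$, the value of an admissible tuple made of $\bar c$ and elements of $S$ does not depend on the tested coordinate. Moreover, $S$ contains every module that meets it and has at most one term of $x$.

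**Lemma 6.2.** Let $j\ge2$. Suppose that Lemma 5.4 has been applied to $x$ and $C$, and gave a window. If $x$ is anchored, we allow several applications, each to the copies in the previous set $B$. Let $U,Y_0,Z$ come from the last application.

After enlarging the skeleton, either one of the four outcomes holds, or some position beyond $Z$ is closely linked to $x$. The formulas witnessing closeness do not depend on the number of applications.

*Proof.* Let $x'$ and $C'$ be the copies in $U$. A *mate* is a position in $U$ that, at one of the samplings, lies termwise in the same cell as the current copy of $x$.

Mates, and $x'$ itself, are closely linked to $x$. To see this, suppose first that $x$ is anchored. An anchored test in a later set $B$ is also a test for all earlier copies, because it is wide and a discarded unit never returns. A mate either passes the same test or shares units with one of its moving coordinates.

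For a single application, use instead a test with an entry outside the block at which $x$ is spread. Such a test exists whenever the cells of $x$ have several units, and (†) applies to it. The last sampling is handled as in (W3).

If $x'$ is outside $Y_0$, we are done by (W3). Otherwise, let $Y_0\supseteq Y_1\supseteq\dots\supseteq Y_h=Y$ be the blocks containing $x'$ in the refinement tree of $Y_0$ in $U$. By (W1), $h<c$. Put the first $c$ levels of all these trees into the skeleton, so that $C'\subseteq Y$.

**Climbing.** Suppose that a position $p$ in $U\setminus Y$ is closely linked to $x$. If $p$ lies in one unit, we have the unit outcome. If $p$ is outside $Y_0$, we are done by (W3). So let $p$ lie in $Y_{l-1}\setminus Y_l$. If a mate lies outside $Y_{l-1}$, continue with that mate instead.

Otherwise, some unit outside $Y_{l-1}$ is mixed on $Y_l$ together with the unit of $p_0$, and is pure on $Y_l$. This gives a test for a position $p'$ with $p'_i\sim p_i$, having a coordinate $z$ outside $Y_{l-1}$. Make the test tight.

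- If an outer coordinate moves, we have a leak.
- If $z$ moves, continue with $z$.
- If neither happens, we have a soft outcome in $U$, with $S=Y_l$.

The process ends within $c$ steps. From now on, any closely linked position found outside $Y$ is handled by climbing. In particular, we may assume that all mates lie in $Y$.

**Lowering the arity.** For elements of $Y$ in different units, let $E(v,v')$ say that no admissible tuple with an entry in $U\setminus Y$ distinguishes them. We may assume that $E$ is constant on the rainbow pairs of $C'$. For $j=2$, it extends to an equivalence relation, which we put into the skeleton. For $j>2$, apply Theorem 6.1 to the binary relation $E$, with no outer coordinates.

Suppose that $E$ holds on $C'$. No two terms of $x'$ lie in one block of $Y$, so some unit outside $Y$ is mixed on their two units. Hence there is a position $p$ with $p_i\sim x'_i$ that is not $E$-related to the other terms. Take a tight test witnessing this. If an outer coordinate moves, we have a leak. If its coordinate outside $Y$ moves, we climb. Otherwise we have a soft outcome, where $S$ is $C'$ together with the required modules.

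Suppose that $E$ fails on $C'$. Then $x'$ has a tight test with coordinates in $U\setminus Y$. As before, we may assume that these coordinates and the outer ones are constant. Declare them outer as well, with range $U\setminus Y$. This gives an instance on $Y$ of smaller arity. The skeleton can handle all such instances, since blocks of equal depth are disjoint.

If the test has a constant in $Y$, apply Lemma 6.3 to the new instance. Otherwise apply Theorem 6.1 to it; if $C'$ is flat there, the test is a hard outcome. A leak into $U\setminus Y$ is handled by climbing. Every other outcome of the new instance is an outcome in $U$.

**Returning to $W$.** Leaks and unit outcomes carry over directly.

A hard test is wide, so it is also a tight test for $x$. It has a moving inner coordinate. Hence the rainbow tuples in question have at least two entries and are wide, and their values equal those of their copies.

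A soft test has a constant $z$ outside a block that contains all mates. Undo the samplings one at a time. At each, replace $S$ by the elements whose copy lies in $S$ and whose cell does not contain $z$. Tuples made of $\bar c$ and such elements are wide. They can be moved into $S$ with $\bar c$ fixed, because $S$ contains the relevant sampled modules.

The new set contains the current copy of $C$. Indeed, the condition that a cell meets $U$ only inside that block is a listed relation, and it holds for $x$. The new set also contains the required modules, since these lie in atoms. ∎

**Lemma 6.3.** For every class of instances of arity $j\ge2$, there is a skeleton for which every anchored position and every star around it have one of the four outcomes.

*Proof.* Apply Lemma 5.4 repeatedly, passing to $B$ each time. The copies stay anchored, so the first alternative never occurs. Apply Lemma 6.2 to each window. By (W2) and Lemma 5.5, only boundedly many windows can yield a position beyond $Z$. ∎

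### 6.2 Proof of Theorem 6.1

Partition $W$ by $\Theta$-types over $O$, and put the partition into the skeleton. If the terms of $x$ have different types, then $x$ is $\Psi_j$-linked to a position in $O$, for a suitable $\Psi_j$. So we may treat each class as a separate instance. Then no position in $W$ is $\Theta$-linked to one in $O$, and leaks are impossible.

For $j=1$, also partition $W$ by the values on all outer tuples. Terms in different classes would give a leak. So $C$ lies in one class and is flat. Assume now that $j\ge2$.

**One round.** Take the skeleton of Lemmas 5.4 and 6.2, for a single application. List $\sim$ and the equivalences $\approx$ of all earlier rounds, and apply Lemma 3.5.

For a child $X$ of a node $t$, let $v\equiv_X v'$ if $v$ and $v'$ have the same colour and cannot be distinguished, in admissibility or in value, by tuples whose other inner entries lie below siblings of $X$.

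The hypothesis of Lemma 4.3 holds. Otherwise there are mutually indiscernible sequences $(X_a)$ and $y$, with the terms of $y$ pairwise inequivalent for $X_0$. The nodes $X_a$ are nested. The sequence $y$ is linked to a position below the siblings of $X_0$, since $\Psi_0$-links into $O$ are excluded. A term of that position cuts both sequences, a contradiction.

For each node $t$ and each colour, the representatives of that colour in the children of $t$ form a new sub-instance. By Lemma 4.3, the elements of all new instances are indexed. So we can perform the next round on all of them at once.

**Stages.** Group the rounds into *stages*. Within a stage the units stay fixed. At its end, replace the units by the classes of the last equivalence $\approx$.

Add to the skeleton the preimages, under the representative maps, of the stars of all rounds. Also add the tree of Lemma 3.5 for the whole construction.

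Follow $x$ through the rounds, replacing it by its representatives. They are linked to $x$ in the skeleton, so they remain spread by Lemma 3.5(b). Let $x^*$ be the last position obtained. In round $r$, its colour class $C_r$ is a star around it. This star contains all later instances, and tuples that are rainbow later are rainbow in $C_r$.

If some $C_r$ is flat, so is its preimage, because representatives preserve values on rainbow tuples. That preimage catches $x$, so $C$ is flat. Suppose then that no $C_r$ is flat. Each round gives $x^*$ a hard, soft or unit outcome, or a position beyond $Z$.

Within one stage, only boundedly many rounds give something other than a hard outcome.

- For positions beyond $Z$, this follows from (W2) and Lemma 5.5.
- For unit outcomes, apply Lemma 3.4 to the formula $v\sim c$.
- For soft outcomes, fix the tested coordinate and the set of constant coordinates. Apply Lemma 3.4 to the formula saying that the two tuples of a test are admissible and have different values. The moving coordinates of later tests lie in $C_r\subseteq S$, so the formula fails on them.

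These bounds depend only on the class of instances at the start of the stage. Choose each stage long enough to contain a hard outcome.

Take one hard outcome from each stage, all with the same tested and constant coordinates. Their moving coordinates are $\Psi_0$-linked to $x^*$. The tuples of a later hard test are admissible for the new units, so their moving entries are rainbow in each earlier $C_r$. Thus Lemma 3.4 applies to the formula
$$R(\bar c,v,\bar u)\not\leftrightarrow R(\bar c,v',\bar u).$$
Both this formula and $\Psi_0$ mention only $R$. The resulting bound is therefore independent of the stages. Taking sufficiently many stages gives a contradiction. ∎

## 7 Connecting linked positions

**Theorem 7.1.** For every finite $\Psi$ there is a skeleton in which no finite set of nodes separates two $\Psi$-linked positions of elements.

### 7.1 Exceptional children

For each $\psi(y;\bar x)\in\Psi$ and a large $N$, consider the relation
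$$\exists y\ \bigwedge_{a\le N}\psi(y;\bar u_a)\wedge\neg\psi(y;\bar v_a).$$
Flatten these relations by Theorem 6.1, with trivial units and no outer coordinates. Let $T$ be the coloured tree given by Lemma 3.5.

By compactness, each relation is constant on the rainbow tuples of every colour class that meets enough children. It is constantly false, by the Sauer–Shelah lemma and the bounded VC-dimension of $\psi$. So, in such a class and for each $y$, one truth value of $\psi(y;\cdot)$ is *rare*: some $N|\bar x|$ children meet all rainbow tuples with that value.

Call a child $X$ *exceptional* for $y$ if, for some $\psi$ and some such class, there are $N|\bar x|+1$ tuples with the rare value whose sets of children pairwise meet exactly in $X$. Such a child belongs to every small hitting set. Hence $y$ has boundedly many exceptional children at each node.

Let $x$ be spread with children $X_i$, and let $y$ be $\Psi$-linked to $x$. By indiscernibility, increasing tuples of terms avoiding $x_i$ do not have the rare value for $y_i$. Some tuple containing $x_i$ does. So $X_i$ is exceptional for $y_i$.

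### 7.2 Rich sets

Fix a large $n$. For each node $t$ of $T$, we define two kinds of rich sets of elements.

A set is *A-rich for $t$* if it has $n$ elements with pairwise different sets of exceptional children of $t$.

Let $I(s,s')$ be the set of elements below $s'$ but not below $s$. Let $f(s;y,y')$ be the lowest proper ancestor $s'$ of $s$ such that $y,y'$ have different $\Psi$-types over $I(s,s')$. A set is *B-rich for $t$* if it has elements $y_0,\dots,y_n$ for which there are nodes $s_0,\dots,s_n=t$, where $s_j$ is the highest of the nodes $f(s_{j-1};y_j,y_l)$ with $l<j$.

For each kind and each $t$, process $T$ bottom-up. A node $p$ is a *top for $t$* if its *piece* is rich for $t$. The piece consists of the elements below $p$ that are below no lower top. This is definable. Every rich set has an element below a top that lies at or below the least common ancestor of the set.

**Lemma 7.2.** For either kind, there are no mutually indiscernible moving sequences $(t_a)$ and $(p_b)$ such that every $p_b$ is a top for every $t_a$.

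*Proof.* Suppose there are. Let $\bar y$ witness that the piece of $p_0$ is rich for $t_0$. Each entry of $\bar y$ cuts $(p_b)$, so $(t_a)$ is indiscernible over $\bar y$.

*Claim.* Let $\bar c$ consist of nodes that cut $(t_a)$. The entries of $\bar y$ have boundedly many types over $\bar c$, for $\Psi$ and for the relation "exceptional". The bound is independent of $n$.

Indeed, $(p_b)$ is indiscernible over $\bar c$ by Fact 3.2. Choose many of the nodes $p_b$. Each of the types is then realised below each chosen node, outside the chosen nodes strictly below it. This gives an array defined by fixed formulas, and proves the claim.

For kind A, apply the claim to the exceptional children of $t_0$. This is a contradiction.

For kind B, choose witnesses $s_j(a)$ for all $t_a$, indiscernibly over $\bar y$. Since $s_j(a)$ and $\bar y$ determine $t_a$, each $s_j$ is linked to $t$. Put $I_j(a)=I(s_{j-1}(a),s_j(a))$. For each $j$, these sets are either pairwise disjoint or pairwise intersecting.

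If they are disjoint, choose parameters in $I_j(a)$ that separate $y_j$ from all earlier $y_l$. These parameters are linked to $s_{j-1}$ or $s_j$, hence to $t$. By the claim, there are boundedly many such $j$.

If they intersect, the nodes $s_j(a)$ are nested. Fix finitely many indices $a$, and let $z_j$ be a deeper term of $s_j$. For these indices, $s_l(a)$ is an ancestor of $z_j$ exactly when $l\ge j$.

Mark all nodes $s_l(a)$ with these indices. Join marked nodes $s$ and $f(s;y,y')$ for $y,y'$ in $\bar y$. By indiscernibility, the components correspond exactly to the indices $a$. These components, and the ancestor relations to the nodes $z_j$, define an array by fixed MSO formulas. So there are boundedly many such $j$ as well. This contradicts the choice of $n$. ∎

### 7.3 Proof of Theorem 7.1

Add the following edges to $T$.

1. Join $t$ to every B-top for $t$.
2. Join a child $X$ of $t$ to every A-top for $t$ whose piece has an element for which $X$ is exceptional.
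3. Join a child $X$ of $t$ to a child $Y$ of $t'$ if the following condition and its symmetric version hold. The node $t'$ is an A-top for $t$, and its piece has an element below $Y$ for which $X$ is exceptional.

These edges contain no infinite biclique. For rule 1, this is Lemma 7.2.

For rule 2, take mutually indiscernible sides $(X_a)$ and $(p_b)$. If the parents of the $X_a$ move, Lemma 7.2 applies. If the parent is constant, the element witnessing the edge $X_0p_0$ cuts both sequences.

For rule 3, Lemma 7.2 applies if both parents move. Suppose that the parent of the $X_a$ is constant. The witness $y$ below $Y_0$ cuts $(X_a)$. It also cuts $(Y_b)$. This is clear if these nodes are incomparable. If they are nested, their parents are tops, so $y$ is not below the deeper ones.

By Fact 3.1(b), the edges lie in a skeleton. Let $x,y$ be $\Psi$-linked, and let $J=(a,b)$ be an interval of indices. If $x$ is spread, its *zone* over $J$ is the union of the subtrees at the children $X_i$ with $i\in J$. If $x$ is strung, its zone is the part of $T$ below one of $h_a,h_b$ but not below the other.

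Zones over disjoint intervals are disjoint. Each node of a zone is connected within the zone to a term of the position. A finite set misses the zones of both $x$ and $y$ over some $J$. So it suffices to find an edge between these two zones, for every $J$.

*$x$ is spread at $t$ and $y$ is strung.* Any $n$ terms of $y$ with indices in $J$ form an A-rich set. One of them, $y_i$, lies in a piece whose top is in the zone. Rule 2 joins this top to $X_i$.

*Both are spread, at $t$ and $t'$.* If $y_i$ has an A-top for $t$ at or below its child $Y_i$, use rule 2. Argue symmetrically for $x_i$. Otherwise their tops are $t'$ and $t$, and rule 3 joins $X_i$ to $Y_i$.

*Both are strung.* Choose $n+1$ indices in $J$, ordered upwards along the string of $x$. The term of $y$ at each of them is separated from the earlier ones by terms of $x$ with arbitrarily close indices. Take $s_0$ on the string, inside the zone and below the chosen indices. Then all $s_j$ exist and stay in the zone of $x$. The chosen terms of $y$ form a B-rich set for $s_n$, so some B-top for $s_n$ lies in the zone of $y$. Rule 1 applies. ∎

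## 8 Closing the loop of implications

*Proof of Theorem 2.1.* The implication (2)→(3) is immediate, since colours can be parameters. The implication (3)→(1) holds because trees do not transduce all grids [12].

We prove (1)→(2). Let $m$ be the maximal arity. Take the set $\Psi$ that Section 3.2 provides for the atomic formulas. Apply Theorem 7.1 and then Lemma 3.5, obtaining a definable tree. Below, types are atomic types of tuples of length at most $m$, and nodes of the tree are identified with their sets of elements.

Let $X$ be a union of children of a node. We claim that tuples from $X$ have boundedly many types over the complement of $X$. Otherwise, in the limit, some position in $X$ is $\Psi$-linked to a position outside $X$. By Lemma 3.5(c), a finite set separates them, contradicting Theorem 7.1.

Fix a node $t$. Call a tuple *small* if it lies in one child of $t$. For a set $S$ of children, let $P_S$ consist of their elements and all elements outside $t$.

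*Claim.* There is a bounded $S$ such that any two small tuples outside $S$ with the same type over $P_S$ have the same type over the complement of their own children.

To prove it, repeatedly pick a violating pair $\bar a_i,\bar a'_i$ and a distinguishing tuple $\bar b_i$, and add their children to $S$. If this goes on for long, pass to a long subsequence in which no $\bar b_i$ meets the child of any $\bar a_l$ or $\bar a'_l$. The tuple $\bar b_i$ distinguishes the $i$-th pair but no later pair. So the union of the children of these pairs has many types over its complement, a contradiction.

There are boundedly many types over $P_S$. Enlarge $S$ by boundedly many children so that every type of a small tuple outside $S$ occurs in more than $2m$ children.

Now take any tuple below $t$. By the claim, its parts in children outside $S$ can be moved, one at a time, to spare children. Hence its type over the complement of $t$ is determined by the following data:

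- its partition into children;
- the types over $P_S$ of its parts outside $S$;
- for each child in $S$, the type of its part there over the complement of that child.

Name the types at each node by bounded numbers. All these dependencies become finite tables, which we store as colours of the nodes. An MSO formula evaluates the type of a tuple bottom-up, and reads off the relations at the root. This gives $\sigma$, and guessing the tree with its colours gives $\tau$. ∎

*Proof of Corollary 2.2.* If a class transduces all finite graphs, then finite satisfiability over graphs reduces to its MSO theory by backwards translation. That theory is then undecidable. So a class with a decidable MSO theory is MSO-dependent, and Theorem 2.1 applies. ∎

*Proof of Corollary 2.3.* Grids transduce every class of finite structures, so a class that is not MSO-dependent is equivalent to the grids. Any other class is equivalent to a class of coloured trees, by Theorem 2.1. Coloured trees are equivalent to their incidence structures, so Theorem 1.3 applies. ∎
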